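\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand\tr{\operatorname{tr}}
\newcommand\cof{\operatorname{cof}}
\renewcommand\div{\operatorname{div}}
\newcommand\curl{\operatorname{curl}}
\newcommand\R{\mathbb R}
\newcommand\M{\mathbb M}
\newcommand\X{\mathbb X}
\newcommand\A{\mathcal A}
\newcommand\CC{\mathcal C}
\newcommand\E{\mathcal E}
\newcommand\J{\mathcal J}
\newcommand\U{\mathcal U}
\newcommand\Y{\mathcal Y}
\newcommand\PP{\mathcal P}
\newcommand\Th{\mathcal T_h}
\newcommand\x{\times}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Mixed methods for nonlinear elasticity]{Mixed finite element methods
for nonlinear elasticity with weakly imposed compatibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
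We construct finite element methods of every order for three-dimensional
nonlinear elasticity that converge under the hypotheses of Ball's existence
theorem. The minimizer need not be regular, the stored energy may blow up under
compression or enforce incompressibility, and a Lavrentiev gap may be present.
No parameter has to be adapted to the solution. The methods discretize a
Hellinger--Reissner principle in which the deformation is never differentiated
and the stresses conjugate to the deformation gradient, its cofactor, and its
determinant lie in three consecutive spaces of the de~Rham complex. For the
displacement boundary value problem, the same methods converge at the optimal
rate to every smooth stable equilibrium, without smallness assumptions and
uniformly up to and including the incompressible limit.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The stable configurations of a hyperelastic body with reference domain
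$\Omega\subset\R^3$ are found by minimizing the energy
\begin{equation}\label{energy}
E(v)=\int_\Omega\bigl(W(\nabla v)-f\cdot v\bigr)\,dx
\end{equation}
over deformations $v:\Omega\to\R^3$. Here $f$ is the body force and $W$ is the
stored energy. Except in \S~\ref{sec:contact}, we prescribe $v=u_0$ on all of
$\partial\Omega$. A realistic $W$ is not convex, and it is not finite
everywhere: $W(F)\to\infty$ as $\det F\to0^+$, and for an incompressible
material $W(F)=\infty$ unless $\det F=1$. Ball \cite{Ball77} proved in 1977
that minimizers exist if $W$ is coercive and \emph{polyconvex}, that is,
\begin{equation}\label{poly}
W(F)=g(M(F)),\qquad M(F)=(F,\cof F,\det F),
\end{equation}
with $g$ convex. The coercivity hypothesis was weakened by M\"uller, Qi, and
Yan \cite{MQY}.

This existence theory has lacked a matching approximation theory. Very little
is known about the regularity of the minimizers, or about their approximability
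in energy by piecewise polynomials \cite{Ball02}. The infimum of $E$ over
Lipschitz maps can even be strictly larger than the minimum. This Lavrentiev
phenomenon was exhibited for polyconvex materials, under suitable boundary
conditions, by Foss, Hrusa, and Mizel \cite{FHM} in two dimensions, and by Almi,
Kr\"omer, and Molchanova \cite{AKM} in the presence of a non-interpenetration
constraint. When it occurs, minimization of $E$ over continuous piecewise
polynomials cannot reach the minimum energy, however fine the mesh.

Several remedies have been proposed. Ball and Knowles \cite{BK} decoupled the
unknown from its gradient up to a tolerance, and Negr\'on-Marrero \cite{Negron}
applied this idea to three-dimensional elasticity. Li \cite{Li} truncated the
integrand, and Carstensen and Ortner \cite{CO} analyzed a general class of
penalty methods. These methods converge provided that the mesh is fine enough
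relative to the regularization parameter, but how fine depends on the unknown
minimizer and is not quantified. Ortner \cite{Ortner} showed that the
Crouzeix--Raviart method converges with no such proviso if $W$ is convex, an
assumption which excludes finite elasticity. Error estimates are available for
regular solutions; see Le~Tallec \cite{LeTallec} for incompressible materials,
Carstensen and Dolzmann \cite{CD} for polyconvex materials under small loads,
and Braess and Ming \cite{BM} for nearly incompressible materials. We know of
no explicitly specified method that has been proved to converge under the
hypotheses of the existence theorem alone.

For linear elasticity, Arnold, Falk, and Winther \cite{AFW} obtained simple
locking-free elements of all orders from the Hellinger--Reissner principle. They
imposed the troublesome constraint, symmetry of the stress, only weakly, took
all their spaces from discrete de~Rham complexes, and presented their elements
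as a step toward more complicated material models. The linear theory is by now
highly developed; see, e.g., \cite{HuZhang,GH,BPZ}. In this paper we use the
same two design principles for \eqref{energy}. The constraints to be imposed
weakly are now the relations between a deformation and its gradient, cofactor,
and determinant. They lead to the functional
\begin{equation}\label{HR}
\J(\tau,v)=\ell(\tau)-\int_\Omega\bigl(g^*(\tau+K_v\tau)
+v\cdot(\div\tau_1+f)\bigr)\,dx,
\end{equation}
where $g^*$ is the convex conjugate of $g$, the linear functional $\ell$
contains the boundary data, $\tau=(\tau_1,\tau_2,\tau_3)$ consists of two
matrix fields and a scalar field, and
\begin{equation}\label{defK}
K_v\tau=\bigl(\tfrac12\,v\x\curl\tau_2,\ \tfrac13\,v\otimes\nabla\tau_3,\ 0\bigr).
\end{equation}
We shall see that $E(v)=\sup_\tau\J(\tau,v)$. No derivative of $v$ occurs in
\eqref{HR}, so $v$ may be approximated by discontinuous polynomials, while
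$\tau$ is approximated by standard $H(\div)$, $H(\curl)$, and $H^1$ elements.
We add a single side condition, that $\curl\tau_2$ and $\nabla\tau_3$ be
bounded by $h^{-1/2}$. The discrete energy then responds only to the $L^3$
error in the deformation. Unlike the error in the gradient, this tends to zero
at a known rate for every deformation of finite energy. Consequently the method
converges for every material in the class of \cite{Ball77}. We also prove that
this generality costs no accuracy when the solution is smooth and stable.

Several ingredients have precedents. The divergence structure of the minors is
the basis of \cite{Ball77}, and testing the minors against differential forms
is the basis of the theory of Cartesian currents \cite{GMS}. Bonet, Gil, and
Ortigosa \cite{BGO} introduced computational Hellinger--Reissner formulations
built on $g^*$, with a continuous deformation. Angoshtari, Faghih Shojaei, and
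Yavari \cite{ASY} used de~Rham elements for nonlinear strains and stresses. Awi
and Gangbo \cite{AG} used duality and finite dimensional spaces of test fields
to study a particular polyconvex functional. Our error analysis uses the
relative energy of the minors, in the spirit of \cite{Zhang,LT}, and a
compactness argument of the kind familiar for forms satisfying a G\aa rding
inequality.

The paper is organized as follows. The method and the two main theorems are
stated in \S~\ref{sec:prelim}. The variational principle is derived in
\S~\ref{sec:HR}, and convergence is proved in \S~\ref{sec:conv}. In
\S~\ref{sec:expand} we expand the discrete energy about a smooth equilibrium.
This gives error estimates for the deformation and strains in
\S~\ref{sec:error}, and for the stresses in \S~\ref{sec:stress}. In
\S~\ref{sec:contact} we extend the convergence theorem to traction-free
boundaries and self-contact. In \S~\ref{sec:simple} we give a variant whose
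deformation and strains are all piecewise constant.

\section{Notation, statement of main results, and preliminaries}
\label{sec:prelim}
Let $\Omega$ be a bounded Lipschitz polyhedron, $\M$ the space of $3\x3$
matrices, and $\X=\M\x\M\x\R$, with elements $m=(F,H,J)$. The operators $\div$
and $\curl$ act on matrices by rows. For $a\in\R^3$ and $F\in\M$, the matrix
$a\x F$ is formed by columns. In terms of the rows $F_k$ of $F$, and with
summation over repeated indices,
\[
(a\x F)_i=\varepsilon_{ijk}a_jF_k,\qquad
(\cof F)_i=\tfrac12\varepsilon_{ijk}F_j\x F_k .
\]
The map $F\mapsto a\x F$ is skew-adjoint. The $L^2(\Omega)$ inner product and
norm are written $(\,\cdot\,,\,\cdot\,)$ and $\|\cdot\|$, with a subscript $T$
when they are taken over $T\subset\Omega$.

Let $f\in L^2(\Omega;\R^3)$, let $u_0:\R^3\to\R^3$ be Lipschitz, and set
\[
\A=\{\,v\in u_0+H^1_0(\Omega;\R^3)\mid\cof\nabla v\in L^{3/2}\,\}.
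\]
We put $E=\infty$ outside $\A$, and assume throughout:
\begin{itemize}
\item[(A)] $W=g\circ M$, where $g:\X\to\R\cup\{\infty\}$ is convex and lower
semicontinuous and, for some $c_0>0$, $c_1\in\R$, and $s>1$,
\begin{equation}\label{growth}
g(F,H,J)\ge c_0\bigl(|F|^2+|H|^{3/2}+|J|^s\bigr)-c_1 .
\end{equation}
Moreover $E(v)<\infty$ for some $v\in\A$.
\end{itemize}
It is enough to have \eqref{growth} at the points $M(F)$, since $g$ can then be
replaced by the larger of the two sides. Thus (A) includes the growth
conditions of \cite{Ball77}, with exponents $p\ge2$, $q\ge p/(p-1)$, $s>1$. No
upper bound on $g$ is assumed. We write
\[
\Y=L^2(\Omega;\M)\x L^{3/2}(\Omega;\M)\x L^s(\Omega),\qquad
G(m)=\int_\Omega g(m)\,dx .
\]
The functional $G$ is weakly lower semicontinuous on $\Y$.

For $\tau:\Omega\to\X$ let $d\tau=(\div\tau_1,\curl\tau_2,\nabla\tau_3)$, and
let $\Sigma$ be the space of bounded fields $\tau$ with $d\tau$ bounded. The
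functional $\ell$ in \eqref{HR} is
\[
\ell(\tau)=(M(\nabla u_0),\tau+K_{u_0}\tau)+(u_0,\div\tau_1).
\]

Let $\{\Th\}$ be a shape regular family of tetrahedral meshes of $\Omega$, with
element diameters $h_T$ and $h=\max h_T\le1$. Fix $r\ge0$. Let $V_h$ be the
space of discontinuous piecewise polynomial vector fields of degree at most
$r$, and let $P_h$ denote the $L^2$ projection onto piecewise polynomials of
that degree. In the notation of \cite{AFW}, the stress space is
\[
\Sigma_h\sim\PP_r^+\Lambda^2(\Th;\R^3)\x\PP_r^+\Lambda^1(\Th;\R^3)\x
\PP_r^+\Lambda^0(\Th).
\]
That is, the rows of $\tau_1$ are Raviart--Thomas fields, the rows of $\tau_2$
are N\'ed\'elec edge fields of the first kind, and $\tau_3$ is a Lagrange
function of degree $r+1$. For $\tau\in\Sigma_h\subset\Sigma$, the field $d\tau$
is piecewise of degree at most $r$. The canonical interpolation operators
commute with the derivatives \cite{acta}, and so the interpolant
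$\Pi_h\tau\in\Sigma_h$ satisfies
\begin{equation}\label{interp}
\|\tau-\Pi_h\tau\|_{L^\infty}+\|d(\tau-\Pi_h\tau)\|_{L^\infty}
\le Ch^{r+1}\bigl(\|\tau\|_{W^{r+1,\infty}}+\|d\tau\|_{W^{r+1,\infty}}\bigr).
\end{equation}
Finally, set
\[
|\tau|_*=\|\curl\tau_2\|_{L^\infty}+\|\nabla\tau_3\|_{L^\infty},\qquad
\CC_h=\{\,\tau\in\Sigma_h\mid|\tau|_*\le h^{-1/2}\,\}.
\]
(Any fixed positive multiple of $h^{-1/2}$ would serve as well.) The method is:
\begin{equation}\label{method}
\text{find $u_h\in V_h$ minimizing}\quad
E_h(v)=\sup_{\tau\in\CC_h}\J(\tau,v).
\end{equation}

To define the discrete strains we introduce the compatibility residual
\begin{equation}\label{defR}
R(\tau;v,m)=\ell(\tau)-(m,\tau+K_v\tau)-(v,\div\tau_1),
\end{equation}
for $\tau\in\Sigma$, $v\in L^3$, $m\in\Y$, and the functionals
\[
\rho_h(v,m)=\sup_{\tau\in\CC_h}R(\tau;v,m)\in[0,\infty],\qquad
\E_h(v,m)=G(m)-(f,v)+\rho_h(v,m).
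\]
By Lemma~\ref{minimax} below, $E_h(v)=\min_{m\in\Y}\E_h(v,m)$. We denote by
$m_h=(F_h,H_h,J_h)$ any minimizer of $\E_h(u_h,\,\cdot\,)$. It approximates
$M(\nabla u)$.

\begin{thm}\label{thm:conv}
Assume {\rm(A)}. Then \eqref{method} has a solution on every mesh, and
\[
\lim_{h\to0}\ \min_{V_h}E_h=\min_\A E .
\]
Every sequence of discrete solutions with $h\to0$ has a subsequence along which,
for some minimizer $u$ of $E$,
\[
u_h\to u\ \text{in }L^3,\qquad m_h\rightharpoonup M(\nabla u)\ \text{in }\Y,
\qquad G(m_h)\to\int_\Omega W(\nabla u)\,dx .
\]
If $g(m)-a|F|^p$ is convex and bounded below for some $a>0$ and $p\ge2$, then
also $F_h\to\nabla u$ strongly in $L^p$.
\end{thm}

For the error estimates we make the following assumptions, in which
$\lambda\in[0,\infty]$ is a bulk modulus and $L$ is an arbitrarily large
constant.
\begin{itemize}
\item[(B1)] $g(m)=g_0(m)+\frac\lambda2(J-1)^2$, where $\lambda=\infty$ means
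the constraint $J=1$. For some $\mu>0$, the function $g_0-\frac\mu2|m|^2$ is
convex and lower semicontinuous, and $g_0$ is finite and $C^2$ near a compact
set $\U\subset\X$.
\smallskip
\item[(B2)] $u\in\A$, the field $\bar m=M(\nabla u)$ takes values in $\U$, and
$\det\nabla u\ge1/L$. There is a field $S=Dg_0(\bar m)+(0,0,\pi)$, with
$\pi=\lambda(\det\nabla u-1)$ if $\lambda<\infty$, and with $\det\nabla u=1$ if
$\lambda=\infty$, such that
$\|u\|_{W^{r+2,\infty}}+\|S\|_{W^{r+2,\infty}}\le L$ and
\begin{equation}\label{equil}
(S,DM(\nabla u)\nabla w)=(f,w),\qquad w\in H^1_0(\Omega;\R^3).
\end{equation}
\item[(B3)] For $w\in H^1_0(\Omega;\R^3)$ and $\nu=DM(\nabla u)\nabla w$,
\[
(D^2g_0(\bar m)\nu,\nu)+\min(\lambda,L)\|\nu_3\|^2
+(S,D^2M(\nabla u)[\nabla w,\nabla w])\ge L^{-1}\|w\|^2 .
\]
\end{itemize}
Assumption (B1) holds for the compressible Mooney--Rivlin energies
$g_0=a_1|F|^2+a_2|H|^2+a_3J^2-a_4\log J$, with $a_i>0$, and for their
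incompressible limit. Assumption (B2) says that $u$ is a smooth equilibrium,
with Piola stress $DM(\nabla u)^TS$. Assumption (B3) says that its second
variation is positive; see the remark in \S~\ref{sec:expand}.

\begin{thm}\label{thm:error}
Assume {\rm(B1)--(B3)}. There are positive constants $\delta$, $h_0$, and $C$,
depending only on $\Omega$, $u_0$, $g_0$, $\U$, $L$, $r$, and the shape
regularity, and in particular not on $\lambda$, with the following property.
For $h\le h_0$, the functional $E_h$ attains its minimum over
$\{v\in V_h\mid\|v-u\|\le\delta\}$. Each minimizer $u_h$ lies in the interior of
this set and satisfies
\begin{equation}\label{rates}
\|u-u_h\|+\|M(\nabla u)-m_h\|\le Ch^{r+1},\qquad
|E(u)-E_h(u_h)|\le Ch^{2r+2}.
\end{equation}
If $u$ is the unique minimizer of $E$, then every solution of \eqref{method}
satisfies \eqref{rates} once $h$ is sufficiently small.
\end{thm}

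These theorems concern the discretization only. Like the continuous problem,
\eqref{method} is not convex, and we do not discuss algorithms for solving it.
Integrals are assumed to be evaluated exactly; the variant in
\S~\ref{sec:simple} needs neither $g^*$ nor quadrature of the stored energy.

\section{From the de~Rham complex to a Hellinger--Reissner principle}
\label{sec:HR}
If $v$ is locally in $H^1$ and $\cof\nabla v$ is locally in $L^{3/2}$, then, in
the sense of distributions,
\begin{equation}\label{minors}
\cof\nabla v=\tfrac12\curl(v\x\nabla v),\qquad
\det\nabla v=\tfrac13\div\bigl((\cof\nabla v)^Tv\bigr).
\end{equation}
The first identity follows from the smooth case by density. The second is the
main result of \cite{MQY}. All terms are locally integrable, since $v\in L^6$
locally and $|\det F|\le|\cof F|^{3/2}$. We use \eqref{minors} to show that the
residual \eqref{defR} characterizes compatible strains.

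\begin{lem}\label{compat}
If $v\in\A$, then $R(\tau;v,M(\nabla v))=0$ for all $\tau\in\Sigma$.
Conversely, if $v\in L^3$ and $m\in\Y$ satisfy $R(\tau;v,m)=0$ for all
$\tau\in C^\infty(\bar\Omega;\X)$, then $v\in\A$ and $m=M(\nabla v)$.
\end{lem}
\begin{proof}
Extend $v\in\A$ by $u_0$ outside $\Omega$. Then \eqref{minors} holds on $\R^3$
for both $v$ and $u_0$. The fields
\[
v-u_0,\qquad\tfrac12(v\x\nabla v-u_0\x\nabla u_0),\qquad
\tfrac13\bigl((\cof\nabla v)^Tv-(\cof\nabla u_0)^Tu_0\bigr)
\]
are integrable and vanish outside $\Omega$. Their gradient, curl, and
divergence on $\R^3$, respectively, are the three components of
$M(\nabla v)-M(\nabla u_0)$, which are integrable too. By a partition of unity,
inward translation, and mollification, each field is a limit in $L^1$, together
with the indicated derivative, of smooth fields compactly supported in
$\Omega$. We may therefore integrate by parts against $\tau_1$, $\tau_2$, and
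$\tau_3$ without boundary terms. The sum of the three resulting identities is
$R(\tau;v,M(\nabla v))=0$.

For the converse, $\tau=(\tau_1,0,0)$ gives
$(F-\nabla u_0,\tau_1)=-(v-u_0,\div\tau_1)$. Hence the extension of $v-u_0$ by
zero is in $H^1(\R^3)$, so $v-u_0\in H^1_0$ and $F=\nabla v$. Compactly
supported fields $(0,\tau_2,0)$ now give
$H=\frac12\curl(v\x\nabla v)=\cof\nabla v$, so $v\in\A$. Finally the fields
$(0,0,\tau_3)$ and \eqref{minors} give $J=\det\nabla v$.
\end{proof}

For fixed $v$ the residual is affine in $m$. The strains can therefore be
eliminated by convex duality.

\begin{lem}\label{minimax}
Let $v\in L^3$ and let $\CC\subset\Sigma$ be convex and nonempty. Then
\[
\sup_{\tau\in\CC}\J(\tau,v)
=\min_{m\in\Y}\Bigl(G(m)-(f,v)+\sup_{\tau\in\CC}R(\tau;v,m)\Bigr).
\]
\end{lem}
\begin{proof}
Let $\mathcal L(m,\tau)=G(m)-(f,v)+R(\tau;v,m)$. The field $\tau+K_v\tau$ lies
in the dual of $\Y$, and the conjugate of $G$ is the integral of $g^*$
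\cite{Rock68}. Thus $\J(\tau,v)=\inf_m\mathcal L(m,\tau)$, and the left side,
which we call $\alpha$, is at most the right side. Suppose $\alpha<\infty$. By
\eqref{growth}, all sublevel sets of $\mathcal L(\,\cdot\,,\tau)$ are weakly
compact. It thus suffices to show that finitely many of the sets
$\{m\mid\mathcal L(m,\tau^i)\le\alpha\}$, $\tau^1,\dots,\tau^k\in\CC$, always
have a common point. If they have none, then $(\alpha,\dots,\alpha)$ lies
outside the nonempty closed convex set
\[
\{\,y\in\R^k\mid\text{there is $m$ with $\mathcal L(m,\tau^i)\le y_i$ for all
$i$}\,\}.
\]
A strictly separating functional has nonnegative coefficients $t_i$, which we
normalize to have sum one. Then
$\inf_m\mathcal L(m,\sum t_i\tau^i)>\alpha$, a contradiction.
\end{proof}

The choice $\CC=\CC_h$ gives the formula for $E_h$ stated in
\S~\ref{sec:prelim}. The choice $\CC=\Sigma$, together with Lemma~\ref{compat},
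gives the variational principle.

\begin{thm}
For every $v\in L^3(\Omega;\R^3)$, we have $E(v)=\sup_{\tau\in\Sigma}\J(\tau,v)$.
\end{thm}

\begin{remark}
The operator $K$ in \cite[\S~4]{AFW} is, up to sign and identifications, the
cross product with the position $x$. In \eqref{defK} the deformation takes the
place of $x$. Likewise, the algebraic operator $\Xi F=F^T-\tr(F)I$ of that paper
is minus the derivative of $\cof$ at the identity. Because the components of
$\Sigma_h$ form a complex, for a constant vector $a$ we have
$K_a\Sigma_h\subset\Sigma_h$ and $dK_a=0$. The substitution
$\tau\mapsto\tau-K_a\tau$ then shows that $\rho_h$ is unchanged when $v$ and
$u_0$ are translated by $a$. So the method does not depend on the choice of
origin.
\end{remark}

\section{Convergence without regularity}\label{sec:conv}
In this section we prove Theorem~\ref{thm:conv}. Suppose that $v\in V_h$ and
$\rho_h(v,m)<\infty$. By homogeneity,
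\begin{equation}\label{Rbound}
|R(\tau;v,m)|\le h^{1/2}\rho_h(v,m)\,|\tau|_*,\qquad\tau\in\Sigma_h .
\end{equation}
In particular the residual vanishes when $\tau_2=0$ and $\tau_3=0$. By
Lemma~\ref{compat}, it follows that for any $y\in\A$,
\begin{equation}\label{dgrad}
(F-\nabla y,\tau_1)=-(v-P_hy,\div\tau_1),\qquad(\tau_1,0,0)\in\Sigma_h .
\end{equation}
We shall combine this with a standard compactness property.

\begin{lem}\label{compact}
Let $z\in V_h$ and $Z\in L^2(\Omega;\M)$ satisfy $(Z,\tau_1)=-(z,\div\tau_1)$
for all $(\tau_1,0,0)\in\Sigma_h$. Then there is $w\in H^1_0(\Omega;\R^3)$ with
\[
\|\nabla w\|+h^{-1/2}\|z-w\|_{L^3}+\|z\|_{L^6}\le C\|Z\| .
\]
\end{lem}
\begin{proof}
Let $\|z\|_{1,h}^2=\sum_T\|\nabla z\|_T^2+\sum_\gamma
h_\gamma^{-1}\|[z]\|_{L^2(\gamma)}^2$, where $\gamma$ runs over all faces and
$[z]$ is the jump, or the trace on a boundary face. Choose $\tau_1$ with the
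same interior moments as $\nabla z$ and with normal components
$-h_\gamma^{-1}[z]$. Then $-(z,\div\tau_1)=\|z\|_{1,h}^2$, and
$\|\tau_1\|\le C\|z\|_{1,h}$ by scaling. Hence $\|z\|_{1,h}\le C\|Z\|$. Nodal
averaging \cite{KP} gives a piecewise polynomial $w\in H_0^1$ of degree
$\max(r,1)$ with
$\|\nabla w\|^2+\sum_Th_T^{-2}\|z-w\|_T^2\le C\|z\|_{1,h}^2$. The remaining
bounds follow from the Sobolev inequality for $w$ and the inverse estimates
$\|q\|_{L^3(T)}\le Ch_T^{-1/2}\|q\|_T$ and $\|q\|_{L^6(T)}\le Ch_T^{-1}\|q\|_T$.
\end{proof}

The next lemma explains why a Lavrentiev gap does no harm. The deformation is
projected, but its minors are left untouched.

\begin{lem}\label{recover}
If $E(y)<\infty$, then $\E_h(P_hy,M(\nabla y))$ is finite and tends to $E(y)$ as
$h\to0$.
\end{lem}
\begin{proof}
For $\tau\in\Sigma_h$ we have $\div\tau_1\in V_h$, so Lemma~\ref{compat} gives
\[
R(\tau;P_hy,M(\nabla y))=(M(\nabla y),K_{y-P_hy}\tau).
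\]
Therefore
\[
\rho_h(P_hy,M(\nabla y))\le Ch^{-1/2}\|y-P_hy\|_{L^3}
\bigl(\|\nabla y\|+\|\cof\nabla y\|_{L^{3/2}}\bigr).
\]
By the Sobolev--Poincar\'e inequality on each element, the operators
$h^{-1/2}(I-P_h)$ are uniformly bounded from $H^1$ to $L^3$. They tend to zero
on smooth functions, and hence on every $y\in H^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
If $\rho_h(v,m)<\infty$, then \eqref{dgrad} with $y=u_0$ and
Lemma~\ref{compact} give $\|v\|\le C(1+\|F\|)$. By \eqref{growth}, an upper
bound on $\E_h(v,m)$ therefore bounds $\|v\|$, $\|m\|_\Y$, and $\rho_h(v,m)$,
uniformly in $h$. On a fixed mesh, each $R(\tau;v,m)$ is continuous along
sequences converging in $V_h$ and weakly in $\Y$, so $\E_h$ is lower
semicontinuous along them. It is finite somewhere by Lemma~\ref{recover}. Thus
it has a minimizer $(u_h,m_h)$, and $u_h$ solves \eqref{method}. The same lemma
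gives
\begin{equation}\label{limsup}
\limsup_{h\to0}\E_h(u_h,m_h)\le\inf_\A E .
\end{equation}

Consequently $m_h$ and $\rho_h(u_h,m_h)$ remain bounded as $h\to0$. By
Lemma~\ref{compact}, applied to $u_h-P_hu_0$, and Rellich's theorem, we may pass
to a subsequence with $u_h\to u$ in $L^3$ and $m_h\rightharpoonup m$ in $\Y$.
For smooth $\tau$, \eqref{interp} shows that
$\Pi_h\tau+K_{u_h}\Pi_h\tau\to\tau+K_u\tau$ strongly in the dual of $\Y$. With
\eqref{Rbound}, we obtain
\[
R(\tau;u,m)=\lim R(\Pi_h\tau;u_h,m_h)=0 .
\]
By Lemma~\ref{compat}, $u\in\A$ and $m=M(\nabla u)$. Since $\rho_h\ge0$,
\[
E(u)\le\liminf\bigl(G(m_h)-(f,u_h)\bigr)\le\liminf\E_h(u_h,m_h).
\]
Comparison with \eqref{limsup} shows that $u$ is a minimizer, that
$G(m_h)\to G(m)$, and that $E_h(u_h)\to\min E$. The last limit does not depend
on the subsequence.

Under the final hypothesis, $G$ is the sum of $a\|F\|_{L^p}^p$ and another
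weakly lower semicontinuous functional that is bounded below. Since the sum
converges, so does each term. Weak convergence and convergence of the norms
imply strong convergence in $L^p$.
\end{proof}

\section{Expansion about a smooth equilibrium}\label{sec:expand}
From here through \S~\ref{sec:stress} we assume (B1)--(B3), and constants have
the dependence stated in Theorem~\ref{thm:error}. Define the vector
$N(\tau;m)$ by $z\cdot N(\tau;m)=z\cdot\div\tau_1+m\cdot K_z\tau$ for
$z\in\R^3$. Explicitly,
\begin{equation}\label{defN}
N(\tau;m)_j=(\div\tau_1)_j-\tfrac12\varepsilon_{jik}F_i\cdot(\curl\tau_2)_k
+\tfrac13H_j\cdot\nabla\tau_3 .
\end{equation}
Since $R(\tau;u,\bar m)=0$, we have the exact expansion
\begin{equation}\label{Rexp}
\begin{gathered}
-R(\tau;u+e,\bar m+\eta)=b(\tau;e,\eta)+(\eta,K_e\tau),\\
b(\tau;e,\eta):=(\eta,\tau+K_u\tau)+(e,N(\tau;\bar m)).
\end{gathered}
\end{equation}
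The following linearization of Lemma~\ref{compat} requires only that $u\in\A$
be Lipschitz.

\begin{lem}\label{lin}
If $w\in H^1_0$ and $\nu=DM(\nabla u)\nabla w$, then for all $\tau\in\Sigma$,
\begin{equation}\label{linid}
b(\tau;w,\nu)=0,\qquad
(\nu,K_w\tau)=-\tfrac12\bigl(D^2M(\nabla u)[\nabla w,\nabla w],\tau+K_u\tau\bigr).
\end{equation}
Conversely, if $w,\nu\in L^2$ and $b(\tau;w,\nu)=0$ for all
$\tau\in C^\infty(\bar\Omega;\X)$, then $w\in H^1_0$ and
$\nu=DM(\nabla u)\nabla w$.
\end{lem}
\begin{proof}
For $w\in C_c^\infty$, the polynomial
$t\mapsto R(\tau;u+tw,M(\nabla u+t\nabla w))$ vanishes. Its coefficients of $t$
and $t^2$ give \eqref{linid}, which extends to $H^1_0$ by density. For the
converse, the fields $(\tau_1,0,0)$ show that $w\in H^1_0$ and $\nu_1=\nabla w$.
Then $\nu'=\nu-DM(\nabla u)\nabla w$ satisfies $\nu_1'=0$ and
$(\nu',\tau+K_u\tau)=0$. The fields $(0,\tau_2,0)$ give $\nu_2'=0$, after which
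the fields $(0,0,\tau_3)$ give $\nu_3'=0$.
\end{proof}

The exact stress variable $\sigma$ is the solution of the triangular system
$\sigma+K_u\sigma=S$:
\[
\sigma_3=S_3,\qquad\sigma_2=S_2-\tfrac13u\otimes\nabla S_3,\qquad
\sigma_1=S_1-\tfrac12u\x\curl\sigma_2 .
\]
Because $\curl\nabla=0$ and $\div\curl=0$, both $\sigma$ and $d\sigma$ are
polynomials in $u$, $S$, and their first derivatives. They are therefore
bounded in $W^{r+1,\infty}$. Taking $\tau=\sigma$ in the first identity of
\eqref{linid} and using \eqref{equil}, we find
\begin{equation}\label{Nf}
N(\sigma;\bar m)=-f .
\end{equation}

Define the relative energy $D(\eta)=G(\bar m+\eta)-G(\bar m)-(S,\eta)$. By (B1),
\begin{equation}\label{defD}
D(\eta)=\int_\Omega\bigl(g_0(\bar m+\eta)-g_0(\bar m)-Dg_0(\bar m)\cdot\eta\bigr)\,dx
+\frac\lambda2\|\eta_3\|^2\ge\frac\mu2\|\eta\|^2 .
\end{equation}
Let $v=u+e\in V_h$ and $m=\bar m+\eta$, with $\E_h(v,m)<\infty$ and
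$\|e\|\le1$, and write $\rho=\rho_h(v,m)$. From \eqref{Rexp} and \eqref{Nf},
\begin{equation}\label{key}
\E_h(v,m)-E(u)=D(\eta)-(\eta,K_e\sigma)+\rho-R(\sigma;v,m).
\end{equation}
To estimate the last term we apply \eqref{Rexp} and \eqref{interp} to
$\sigma-\Pi_h\sigma$, and \eqref{Rbound} to $\Pi_h\sigma$. This gives
\begin{equation}\label{consist}
|R(\sigma;v,m)|\le Ch^{r+1}(\|\eta\|+\|e\|)+Ch^{1/2}\rho .
\end{equation}
Moreover, \eqref{dgrad} with $y=u$ and Lemma~\ref{compact} give
\begin{equation}\label{poinc}
\|v-P_hu\|_{L^6}+\|e\|_{L^6}\le C(\|\eta\|+h^{r+1}).
\end{equation}

\begin{remark}
By \eqref{linid} with $\tau=\sigma$, the third term in (B3) is weakly
sequentially continuous on $H^1_0$ and is bounded by $C\|\nabla w\|\|w\|$. The
first term is at least $\mu\|\nabla w\|^2$. Fix $\lambda$ and $u$. If (B3) fails
for arbitrarily large $L$, then the violating fields, normalized in $L^2$, are
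bounded in $H^1_0$. They have a weak limit $w\ne0$ at which the second
variation is not positive, and $\cof\nabla u:\nabla w=0$ if $\lambda=\infty$.
Thus, for a single material, (B3) asks only for positivity of the second
variation on the nonzero admissible variations.
\end{remark}

\section{Error estimates}\label{sec:error}
We prove Theorem~\ref{thm:error} by bounding \eqref{key} from above and below.
For an upper bound independent of $\lambda$, we must reduce the residual of
$(P_hu,\bar m)$ without changing the determinant component of $\bar m$. An
elementwise inf-sup condition makes this possible. Write $\bar v=P_hu$.

\begin{lem}\label{infsup}
Let $h$ be sufficiently small. For $\tau\in\Sigma_h$, $T\in\Th$, and
$\theta=\tau+K_{\bar v}\tau$,
\[
h_T\|d\tau\|_T\le C\bigl(\|\theta_1\|_T+\|\theta_2\|_T
+h_T\|P_hN(\tau;\bar m)\|_T\bigr).
\]
\end{lem}
\begin{proof}
On $T$, let $A=\nabla\bar v$ and $F=\nabla u$. Differentiation of \eqref{defK}
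gives
\begin{equation}\label{dtheta}
\begin{aligned}
(\curl\theta_2)_k&=(\curl\tau_2)_k+\tfrac13A_k\x\nabla\tau_3,\\
(\div\theta_1)_j&=(\div\tau_1)_j+\tfrac12\varepsilon_{jik}A_i\cdot(\curl\tau_2)_k .
\end{aligned}
\end{equation}
Substituting in \eqref{defN}, we get
\[
N(\tau;\bar m)_j=(\div\theta_1)_j
-\tfrac12\varepsilon_{jik}(A_i+F_i)\cdot(\curl\theta_2)_k+Q_j\cdot\nabla\tau_3,
\]
where $Q$ is the matrix with rows
\[
Q_j=\tfrac16\varepsilon_{jik}(A_i+F_i)\x A_k+\tfrac13(\cof F)_j .
\]
If $r=0$, then $A=0$ and $Q=\frac13\cof F$. If $r\ge1$, then $A=F+O(h_T)$ and
$Q=\cof F+O(h_T)$. In both cases $Q^{-1}$ is uniformly bounded for small $h$,
since $(\cof F)^{-1}=F^T/\det F$. We solve for $\nabla\tau_3$ and then use
\eqref{dtheta} to obtain the pointwise bound
\[
|d\tau|\le C\bigl(|\div\theta_1|+|\curl\theta_2|+|N(\tau;\bar m)|\bigr).
\]
Let $m_T$ be the mean of $\bar m$ on $T$. Then $N(\tau;m_T)$ is a polynomial of
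degree at most $r$, and so
\begin{equation}\label{freeze}
\|(I-P_h)N(\tau;\bar m)\|_T\le\|N(\tau;\bar m)-N(\tau;m_T)\|_T\le Ch_T\|d\tau\|_T .
\end{equation}
For small $h$ this term can be absorbed. An inverse estimate for the polynomial
$\theta$, whose degree is at most $2r+1$, completes the proof.
\end{proof}

\begin{lem}\label{upper}
For sufficiently small $h$ there is $v\in V_h$ with $\|v-u\|\le Ch^{r+1}$ and
$E_h(v)\le E(u)+Ch^{2r+2}$.
\end{lem}
\begin{proof}
We seek $v=\bar v+z$ and $m=\bar m+\eta$ with $z\in V_h$ and $\eta_3=0$. By
\eqref{Rexp},
\[
-R(\tau;v,m)=(\eta,\tau+K_{\bar v}\tau)+(z,N(\tau;\bar m))
-(u-\bar v,N(\tau;\bar m))+(\eta,K_z\tau).
\]
On an element $T$, the orthogonality of $u-\bar v$ to $V_h$ and \eqref{freeze}
give
\[
|(u-\bar v,N(\tau;\bar m))_T|\le Ch_T^{r+2}|T|^{1/2}\|d\tau\|_T .
\]
By Lemma~\ref{infsup}, this functional of $\tau$ depends only on the polynomial
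triple $(\theta_1,\theta_2,h_TP_hN(\tau;\bar m))$ on $T$. Its norm on the space
of such triples, equipped with the $L^2(T)$ norm, is at most
$Ch_T^{r+1}|T|^{1/2}$. Let $(\eta_1,\eta_2,h_T^{-1}z)$ be its Riesz
representative in that space. By equivalence of norms on polynomials,
\[
\|\eta\|_{L^\infty(T)}\le Ch_T^{r+1},\qquad\|z\|_{L^\infty(T)}\le Ch_T^{r+2}.
\]
With this choice on every element, $R(\tau;v,m)=-(\eta,K_z\tau)$ for all
$\tau\in\Sigma_h$. Hence $\rho_h(v,m)\le Ch^{2r+5/2}$. Since $\eta_3=0$ and $m$
is uniformly close to $\bar m$, \eqref{defD} gives $D(\eta)\le Ch^{2r+2}$. The
lemma now follows from \eqref{key} and \eqref{consist}.
\end{proof}

For the lower bound we must control the indefinite term in \eqref{key}.

\begin{lem}\label{lower}
There is $\delta\in(0,\frac12)$ such that, in the notation of \eqref{key},
\begin{equation}\label{coerc}
(\eta,K_e\sigma)\le(1-\delta)D(\eta)+\tfrac14\rho+\delta^{-1}h^{2r+2}
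\end{equation}
whenever $h\le\delta$ and $\|e\|\le\delta$.
\end{lem}
\begin{proof}
Otherwise there are $\delta_j\to0$, meshes with $h_j\le\delta_j$, data
$(\lambda_j,u_j,S_j)$ satisfying (B1)--(B3), and pairs $(e_j,\eta_j)$ with
$\|e_j\|\le\delta_j$, for which \eqref{coerc} fails. Passing to a subsequence,
we may assume that $u_j\to u$ and $S_j\to S$ in $C^1(\bar\Omega)$, and that
$\min(\lambda_j,L)\to\kappa$. Then $\sigma_j\to\sigma$ and
$d\sigma_j\to d\sigma$ uniformly. The inequality in (B3) holds for the limit,
with $\kappa$ in place of $\min(\lambda,L)$.

Let $t_j=\|\eta_j\|$. The failure of \eqref{coerc} and \eqref{defD} give
\[
\tfrac\mu4t_j^2+\tfrac14\rho_j+\delta_j^{-1}h_j^{2r+2}<Ct_j\|e_j\| .
\]
Thus $0<t_j\le C\delta_j$. By \eqref{poinc}, the right side is at most
$Ct_j(t_j+h_j^{r+1})$. It follows that
\[
h_j^{r+1}/t_j\to0,\qquad\|e_j\|\le Ct_j,\qquad\rho_j\le Ct_j^2 .
\]
By \eqref{dgrad} and Lemma~\ref{compact}, a further subsequence satisfies
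$e_j/t_j\to w$ strongly and $\eta_j/t_j\rightharpoonup\nu$ weakly in $L^2$. For
smooth $\tau$, the residual of $(u_j+e_j,\bar m_j+\eta_j)$ at $\Pi_{h_j}\tau$ is
$O(t_j^2)$, by \eqref{Rbound}. Dividing \eqref{Rexp} by $t_j$ and passing to
the limit, we find $b(\tau;w,\nu)=0$. By Lemma~\ref{lin}, $w\in H^1_0$ and
$\nu=DM(\nabla u)\nabla w$. Using \eqref{linid} and the failure of
\eqref{coerc} again, we obtain
\begin{equation}\label{lim1}
-\tfrac12(S,D^2M(\nabla u)[\nabla w,\nabla w])=(\nu,K_w\sigma)
\ge\limsup t_j^{-2}D_j(\eta_j)\ge\tfrac\mu2 .
\end{equation}
In particular $w\ne0$.

Let $\chi_j$ be the characteristic function of the set where
$|\eta_j|\le t_j^{1/2}$. The complement of this set has measure at most $t_j$,
so $\chi_j\eta_j/t_j\rightharpoonup\nu$ as well. The integrand in \eqref{defD}
is nonnegative. Where $\chi_j=1$, it equals
$\frac12D^2g_0(\bar m)\eta_j\cdot\eta_j+o(1)|\eta_j|^2$, uniformly in $x$. By
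weak lower semicontinuity of nonnegative quadratic forms,
\[
\liminf t_j^{-2}D_j(\eta_j)\ge\tfrac12(D^2g_0(\bar m)\nu,\nu)
+\tfrac\kappa2\|\nu_3\|^2 .
\]
Together with \eqref{lim1}, this contradicts (B3) for the limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:error}]
Take $\delta$ from Lemma~\ref{lower}, and let $h$ be so small that
$Ch^{1/2}\le\frac14$ in \eqref{consist}. If $\|e\|\le\delta$, then
\eqref{key}--\eqref{poinc} and \eqref{coerc} give
\[
\E_h(v,m)-E(u)\ge\delta D(\eta)+\tfrac12\rho-Ch^{r+1}\|\eta\|-Ch^{2r+2}.
\]
By \eqref{defD}, \eqref{poinc}, and Young's inequality, there is $c>0$ with
\[
\E_h(v,m)-E(u)\ge c\bigl(\|\eta\|^2+\|e\|^2\bigr)-Ch^{2r+2}.
\]
For small $h$ the ball $\|v-u\|\le\delta$ contains the field of
Lemma~\ref{upper}. A minimizer over this ball exists by the argument of
\S~\ref{sec:conv}, and its energy is at most $E(u)+Ch^{2r+2}$. The two bounds
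give \eqref{rates}, which places $u_h$ in the interior of the ball for small
$h$. If $u$ is the unique minimizer of $E$, then by Theorem~\ref{thm:conv} all
solutions of \eqref{method} lie in the ball for small $h$.
\end{proof}

\section{Approximation of the stresses}\label{sec:stress}
Let $(u_h,m_h)$ be as in Theorem~\ref{thm:error}. We first show that there is a
discrete stress satisfying the constitutive law and a discrete form of the
equilibrium equation \eqref{Nf}.

\begin{lem}\label{mult}
There is a maximizer $\sigma_h$ of $\J(\,\cdot\,,u_h)$ over $\CC_h$ such that
\begin{equation}\label{EL}
S_h:=\sigma_h+K_{u_h}\sigma_h\in\partial g(m_h)\ \text{a.e.},\qquad
P_h\bigl(N(\sigma_h;m_h)+f\bigr)=0 .
\end{equation}
\end{lem}
\begin{proof}
Let $\psi$ be the support function of $\CC_h$ on the dual space $\Sigma_h^*$. It
is finite exactly on the annihilator of
$Z_h=\{\tau\in\Sigma_h\mid|\tau|_*=0\}$. Define an affine map
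$B:V_h\x\Y\to\Sigma_h^*$ by
\[
B(z,m)\tau=R(\tau;u_h,m)-(z,N(\tau;m_h))=R(\tau;u_h+z,m)+(m-m_h,K_z\tau).
\]
The convex functional $G(m)-(f,u_h+z)+\psi(B(z,m))$ differs from
$\E_h(u_h+z,m)$ by at most $Ch^{-1/2}\|m-m_h\|\|z\|$. This difference is of
second order along segments issuing from $(0,m_h)$, and $(u_h,m_h)$ is a local
minimizer of $\E_h$. So the convex functional has a global minimum at
$(0,m_h)$. Hence $y_h=B(0,m_h)$ minimizes $\varphi+\psi$, where
\[
\varphi(y)=\inf\{\,G(m)-(f,u_h+z)\mid B(z,m)=y\,\}.
\]

The restriction of $B(z,m)$ to $Z_h$ vanishes at $(P_hu-u_h,\bar m)$. The
functional $G$ stays finite under all uniformly small perturbations of
$\bar m$, with third component zero if $\lambda=\infty$. Bounded perturbations
are dense among those in $\Y$, and $Z_h$ has finite dimension. Therefore $0$ is
a relative interior point of the set of restrictions to $Z_h$ of elements of
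$\operatorname{dom}\varphi$. It follows that the subspace
$\operatorname{dom}\psi$ meets the relative interior of
$\operatorname{dom}\varphi$. At such a point $\varphi>-\infty$, so $\varphi$ is
proper. The sum rule \cite[Theorem 23.8]{Rock70} now gives
$\sigma_h\in\partial\psi(y_h)$ with $-\sigma_h\in\partial\varphi(y_h)$.

The first inclusion says that $\sigma_h\in\CC_h$ and
$R(\sigma_h;u_h,m_h)=\rho_h(u_h,m_h)$. The second says that $(0,m_h)$ minimizes
$G(m)-(f,u_h+z)+B(z,m)\sigma_h$. Variation of $m$ and of $z$ gives \eqref{EL}
and $\J(\sigma_h,u_h)=E_h(u_h)$.
\end{proof}

\begin{thm}\label{thm:stress}
In addition to {\rm(B1)--(B3)}, suppose that $r\ge1$, that the meshes are
quasi-uniform, and that $g_0(m)=g_1(F,H)+g_2(J)$ with $Dg_1$ Lipschitz. Then,
for small $h$, every $\sigma_h\in\Sigma_h$ satisfying \eqref{EL} obeys
\[
\|(S-S_h)_1\|+\|(S-S_h)_2\|+\inf_{c\in\R}\|(S-S_h)_3-c\|\le Ch^{r+1},
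\]
with $C$ independent of $\lambda\in[0,\infty]$.
\end{thm}
\begin{proof}
The first two components of $S_h$ are $Dg_1(F_h,H_h)$, so their estimate follows
from \eqref{rates}. Let $\tau=\sigma_h-\Pi_h\sigma$ and
$\beta=1+h^{-1/2}\|d\tau\|$. By an inverse estimate,
$\|d\sigma_h\|_{L^3}\le C\beta$. By \eqref{interp},
\[
\theta:=\tau+K_{\bar v}\tau=S_h-S-K_{u_h-\bar v}\sigma_h+O(h^{r+1}).
\]
Hence \eqref{poinc} gives $\|\theta_1\|+\|\theta_2\|\le Ch^{r+1}\beta$. From
\eqref{Nf} and \eqref{EL},
\begin{equation}\label{Nerr}
\begin{gathered}
P_hN(\sigma_h-\sigma;\bar m)=P_hq,\qquad q:=N(\sigma_h;\bar m)-N(\sigma_h;m_h),\\
\|q\|_{L^{6/5}}\le C\|\bar m-m_h\|\,\|d\sigma_h\|_{L^3}\le Ch^{r+1}\beta .
\end{gathered}
\end{equation}
Since $h\|P_hq\|\le C\|q\|_{L^{6/5}}$, Lemma~\ref{infsup} yields
$\|d\tau\|\le Ch^r\beta$. As $r\ge1$, we conclude for small $h$ that
$\beta\le C$ and $\|d(\sigma_h-\sigma)\|\le Ch^r$.

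Now apply the first identity of \eqref{linid} to $\sigma_h-\sigma$. For
$w\in H^1_0$, using \eqref{Nerr},
\begin{multline*}
\bigl|(DM(\nabla u)\nabla w,\,S_h-S-K_{u_h-u}\sigma_h)\bigr|\\
=\bigl|(w-P_hw,N(\sigma_h-\sigma;\bar m))+(P_hw,q)\bigr|\le Ch^{r+1}\|\nabla w\| .
\end{multline*}
The first two components of $S_h-S-K_{u_h-u}\sigma_h$ are $O(h^{r+1})$ in $L^2$.
It follows that
\[
\bigl|\bigl((S_h-S)_3,\div((\cof\nabla u)^Tw)\bigr)\bigr|\le Ch^{r+1}\|\nabla w\| .
\]
Multiplication by $(\cof\nabla u)^T$ is an isomorphism of $H^1_0$, and $\div$
maps $H^1_0$ onto the $L^2$ functions of mean zero. This gives the estimate for
the third component.
\end{proof}

\section{Traction-free boundaries and self-contact}\label{sec:contact}
We now extend the convergence theorem in two directions. We do not claim the
rates \eqref{rates} in either setting.

First, suppose that $v=u_0$ is prescribed only on a part $\Gamma$ of
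$\partial\Omega$, which is a nonempty union of faces of every mesh, and that
the rest of the boundary is free. We change $\A$ accordingly. In $\Sigma_h$ we
require that the normal trace of $\tau_1$ vanish on
$\partial\Omega\setminus\Gamma$, and that the tangential trace of $\tau_2$ and
the trace of $\tau_3$ vanish on $\partial\Omega$.

Second, suppose that $g=\infty$ for $J\le0$, and add to the definition of $\A$
the condition
\begin{equation}\label{CN}
\int_\Omega\phi(v)\det\nabla v\,dx\le\int_{\R^3}\phi\,dy,\qquad
0\le\phi\in C_c(\R^3).
\end{equation}
By the area formula, this is the almost everywhere injectivity condition of
Ciarlet and Ne\v cas \cite{CN}. Let $\Phi_h$ consist of the nonnegative
continuous piecewise trilinear functions on the grid $h\mathbb Z^3$ that are
supported in $[-1/h,1/h]^3$ and satisfy
$\|\phi\|_{W^{1,\infty}}\le\log(1/h)$. We add to $\E_h$ the nonnegative term
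\[
\rho_h'(v,m)=\sup_{\phi\in\Phi_h}\Bigl((\phi(v),J)-\int_{\R^3}\phi\,dy\Bigr).
\]
By the proof of Lemma~\ref{minimax}, this amounts to subtracting
$(0,0,\phi(v))$ from the argument of $g^*$ in \eqref{HR}, subtracting
$\int\phi$ from $\J$, and maximizing over $\phi$ as well as $\tau$.

\begin{thm}
Theorem~\ref{thm:conv} holds with either or both of these modifications,
provided that $E$ is finite somewhere on the modified class $\A$.
\end{thm}
\begin{proof}
For the first modification, $R(\tau;v,M(\nabla v))$ still vanishes for $v\in\A$
and $\tau\in\Sigma_h$. For $\tau_1$ this is Green's formula. The fields
$\tau_2$ and $\tau_3$, with their curl and gradient, are bounded almost
everywhere limits of smooth compactly supported fields, so \eqref{minors}
applies to them. Thus Lemma~\ref{recover} is unchanged. Lemma~\ref{compact}
holds with $w$ vanishing on $\Gamma$, if the free faces are omitted from
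$\|\cdot\|_{1,h}$. This gives compactness, and shows that the limit $u$ equals
$u_0$ on $\Gamma$. The identity $m=M(\nabla u)$ follows from compactly
supported $\tau$, whose interpolants belong to $\Sigma_h$.

For the second modification, $\rho_h'$ is lower semicontinuous in the same
sense as $\rho_h$. If $y$ has finite energy and satisfies \eqref{CN}, then, with
$s'=s/(s-1)$,
\[
\rho_h'(P_hy,M(\nabla y))\le C\log(1/h)\,
\bigl\|\min(1,|y-P_hy|)\bigr\|_{L^{s'}}\|\det\nabla y\|_{L^s}.
\]
The $L^{s'}$ norm is $O(h^{\min(1,2/s')})$, so Lemma~\ref{recover} persists. It
remains to verify \eqref{CN} for the limit $u$. Let $\phi\ge0$ be Lipschitz
with compact support, with nodal interpolant $\phi_h$, and let $t>0$. For small
$h$ we have $t\phi_h\in\Phi_h$. Also $\phi_h(u_h)\to\phi(u)$ in $L^{s'}$, and
$J_h\rightharpoonup\det\nabla u$ in $L^s$. Since $\rho_h'(u_h,m_h)\le C$, we
obtain $(\phi(u),\det\nabla u)-\int\phi\le C/t$. Letting $t\to\infty$ gives
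\eqref{CN} for such $\phi$, and the general case follows by uniform
approximation.
\end{proof}

\section{A simplified element}\label{sec:simple}
We return to the setting of \S~\ref{sec:prelim} and take $r=0$. In this case
the strains, like the deformation, may be restricted to piecewise constants.
The stored energy $G(m)$ then requires one evaluation of $g$ per tetrahedron,
and the residual is tested with Whitney forms.

\begin{thm}
For $r=0$, the conclusions of Theorem~\ref{thm:conv} hold for the minimizers
$(u_h,m_h)$ of $\E_h$ over piecewise constant pairs, and for their energies.
\end{thm}
\begin{proof}
Only Lemma~\ref{recover} needs to be replaced. Given $y$ of finite energy, let
$m=P_hM(\nabla y)$, so that $G(m)\le G(M(\nabla y))$ by Jensen's inequality. This
use of element means follows \cite{Ortner}. On an element $T$ with barycenter
$x_T$, set
\[
v=P_hy+\tfrac13P_h\bigl[(\nabla y-P_h\nabla y)(x-x_T)\bigr].
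\]
Then $\|v-P_hy\|_{L^3}\le Ch^{1/2}\|\nabla y-P_h\nabla y\|$, and so
$h^{-1/2}\|y-v\|_{L^3}\to0$. For $\tau\in\Sigma_h$ we have
$\tau_1-P_h\tau_1=\frac13\div\tau_1\otimes(x-x_T)$ on $T$. Hence
\[
(\nabla y-P_h\nabla y,\tau_1)+(y-v,\div\tau_1)=0 .
\]
Since $K_v\tau$ is piecewise constant, Lemma~\ref{compat} now gives
\[
R(\tau;v,m)=(\cof\nabla y,\tau_2-P_h\tau_2)+(\det\nabla y,\tau_3-P_h\tau_3)
+(M(\nabla y),K_{y-v}\tau).
\]
Whitney forms satisfy $|\tau_i-P_h\tau_i|\le Ch|\tau|_*$ for $i=2,3$. Therefore
\[
\rho_h(v,m)\le C(y)\bigl(h^{1/2}+h^{-1/2}\|y-v\|_{L^3}\bigr)\to0 .
\]
This proves \eqref{limsup}, and the rest of the proof of
Theorem~\ref{thm:conv} applies without change.
\end{proof}

\end{document}
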